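\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[equation]{Remarks}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A global inequality for the Dirac determinant]{A sharp global inequality for the determinant of the Dirac operator on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J52, 53C27, 53C18}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian spin three-manifold of positive Yamabe type, with Dirac operator $D$ and conformal Laplacian $L$. We prove that
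\[
\det D^2\ \geq\ 2^{-1/|\pi_1(M)|}\,(\det L)^2,
\]
with equality exactly when $(M,g)$ is conformal to the round sphere. The metric need not be close to the round one, and neither its conformal class nor the topology is fixed.

The factor $(\det L)^2$ is necessary. Although the round three-sphere is a local minimum of $\det D^2$, this determinant tends to zero along metrics of positive sectional curvature, at a rate which shows that the exponent $2$ is optimal. The proof compares the two heat kernels along Brownian loops, after a conformal blow-up that removes the scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

The zeta regularized determinant of a geometric operator assigns a number to each Riemannian metric on a closed manifold, and one would like its extremals to be the distinguished metrics. For surfaces this was established by Onofri \cite{On} and by Osgood, Phillips and Sarnak \cite{OPS}. In higher dimensions the natural operators to consider are the conformally covariant ones, above all the conformal Laplacian $L$ and the Dirac operator $D$. The round metric extremizes $\det L$ and $\det D^2$ within its conformal class, at fixed volume, on $S^4$ \cite{BCY} and on $S^6$ \cite{Br2}. Branson conjectured the same for all even spheres \cite{Br1}. These theorems rest on Polyakov formulas, which describe how the determinant changes inside one conformal class.

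In odd dimensions the two determinants are conformal invariants, as long as the operators are invertible \cite{PR,BO}. The extremal problem then consists entirely in comparing different conformal classes, and no Polyakov formula is available. Okikiolu \cite{Ok} showed that round spheres are local extrema of $\det L$. M{\o}ller \cite{Mo} computed the leading symbol of the Hessian of $\det D^2$, and deduced local extremality at stationary metrics up to finitely many directions. M{\o}ller and {\O}rsted \cite{MO} removed the exceptional directions on odd spheres; see \cite{Or} for a recent account. On $S^3$ the round metric is a local maximum of $\det L$ and a local minimum of $\det D^2$.

These are statements about second variations. The purpose of this paper is to find the global theorem for the Dirac determinant in dimension three. The table shows how it fits with the results just mentioned.

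\begin{center}
\begin{tabular}{llll}
\toprule
Functional & Round sphere & Competing metrics & Source\\
\midrule
$\det D^2$, $n=2,6$ & minimum & conformal, same volume & \cite{On,Br2}\\
$\det D^2$, $n=4$ & maximum & conformal, same volume & \cite{BCY}\\
$\det L$, $n=3$ & maximum & nearby & \cite{Ok}\\
$\det D^2$, $n=3$ & minimum & nearby & \cite{Mo,MO}\\
$\det D^2$, $n=3$ & not a minimum & positively curved & Theorem \ref{C}\\
$\det D^2/(\det L)^2$, $n=3$ & minimum & all Yamabe positive $(M,g)$ & Theorem \ref{A}\\
\bottomrule
\end{tabular}
\end{center}

There is a classical reason to compare $D$ with $L$. Positivity of $L$ forces $D$ to be invertible \cite{Li,Hit}, and Hijazi's inequality \cite{Hij} bounds the lowest eigenvalue of $D^2$ from below by a multiple of that of $L$. Our result is a counterpart for the regularized product of all eigenvalues. To our knowledge it is the first sharp inequality for the Dirac determinant in a dimension above two that is valid across all conformal classes of positive type.

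\subsection{Statement of the results and outline of the proof}
Throughout, $M$ is a closed connected three-manifold with an arbitrary spin structure. For a metric $g$ we write $R$ for the scalar curvature and $\Delta\geq0$ for the Laplacian. We set
\[
L=\Delta+\frac R8,\qquad D^2=\nabla^*\nabla+\frac R4,
\]
where $D$ acts on the complex spinor bundle, of rank two. The metric has \emph{positive Yamabe type} if $L>0$, or equivalently if it is conformal to a metric with $R>0$. For a positive operator $P$ put $\zeta_P(s)=\Tr P^{-s}$ and $\det P=\exp(-\zeta_P'(0))$.

\begin{maintheorem}\label{A}
If $(M,g)$ has positive Yamabe type, then
\begin{equation}\label{main}
\det D^2\ \geq\ 2^{-1/|\pi_1(M)|}\,(\det L)^2,
\end{equation}
where the constant is read as $1$ when $\pi_1(M)$ is infinite. Equality holds if and only if $(M,g)$ is conformally diffeomorphic to the round three-sphere.
\end{maintheorem}

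Together with Perelman's theorem on three-manifolds with finite fundamental group \cite{MT}, this shows that the determinants detect topology.

\begin{corollary}
Among all closed spin three-manifolds of positive Yamabe type, the ratio $\det D^2/(\det L)^2$ has minimum $1/2$, attained only by the round conformal class on $S^3$. If the ratio is at most $1/\sqrt2$, then $M$ is diffeomorphic to $S^3$. If it is at most $1$, then $M$ is diffeomorphic to a spherical space form.
\end{corollary}

Theorem \ref{A} comes from an inequality with a remainder. Write
\[
\Phi(M,g)=\log\det D^2-2\log\det L .
\]
Let $p\in M$ and let $G$ be the Green's function of $L$ with pole at $p$. Then $N=M\setminus\{p\}$, with the metric $G^4g$, is scalar-flat and asymptotically flat. Denote its heat kernels on functions and on spinors by $k^N_t$ and $K^N_t$.

\begin{maintheorem}\label{B}
If $(M,g)$ has positive Yamabe type, then for every $p\in M$,
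\begin{equation}\label{rem}
\Phi(M,g)+\log2\ \geq\ \int_N\int_0^\infty\Big(2k^N_t(x,x)-\tr K^N_t(x,x)\Big)\frac{dt}{t}\,dv(x).
\end{equation}
The integrand is nonnegative. It vanishes identically only if $N$ is flat.
\end{maintheorem}

The last result shows in which respects \eqref{main} cannot be improved. Let $g_\eps$ be the Berger metric obtained from the unit round $S^3$ by multiplying the length of the Hopf fibres by $\eps$. It has positive sectional curvature for $0<\eps\leq1$.

\begin{maintheorem}\label{C}
\textup{(1)} On $(S^3,g_\eps)$, as $\eps\to0$,
\[
\log\det L\sim-\frac{\zeta(3)}{4\pi^2\eps^2},\qquad
\log\det D^2\sim-\frac{\zeta(3)}{2\pi^2\eps^2}.
\]
Hence for every $\theta<2$, including $\theta=0$, the infimum of $\det D^2/(\det L)^\theta$ over positively curved metrics on $S^3$ is zero.

\textup{(2)} On the product of a circle of length $\beta$ with the unit two-sphere, with either spin structure, $\det D^2/(\det L)^2\to1$ as $\beta\to\infty$. Hence the constant in \eqref{main} is optimal for the class of infinite fundamental groups.
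\end{maintheorem}

\begin{remarks}\mbox{}
\begin{itemize}
\item[(1)] The hypothesis on the Yamabe type cannot be dropped. The Berger metric $g_4$ has harmonic spinors \cite{Hit}, whereas its conformal Laplacian $\Delta-3$ is invertible by the list of eigenvalues in Section \ref{sharp}.
\item[(2)] The theorem is special to dimension three. In dimensions $5,9,13,\dots$ the local results of \cite{Ok,MO} already show that the round sphere minimizes no ratio $\det D^2/(\det L)^\theta$ with $\theta\geq0$. We prove nothing about Branson's conjecture in even dimensions. Nor do we claim that the constant in \eqref{main} is optimal for a nontrivial finite group.
\item[(3)] In physical terms, $-\Phi/2$ is the free energy of one conformally coupled complex scalar and one Dirac fermion. This is the field content of a free chiral multiplet, whose value $\frac12\log2$ on the round sphere is well known \cite{KPS}. Theorem \ref{A} says that this value is the global maximum. The free energies of Berger spheres, including their divergence under collapse, have been studied in \cite{Do,BBV}. We include a proof of the asymptotics that we need.
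\end{itemize}
\end{remarks}

Here is the idea of the proof. If $R\geq0$, each Brownian loop contributes a nonnegative amount to $2\Tr e^{-tL}-\Tr e^{-tD^2}$. This alone does not give a sign for $\Phi$, because zeta regularization subtracts a divergent term proportional to $\int R$. In dimension three, however, nothing else is subtracted. We therefore use conformal invariance to push all the scalar curvature into a very small ball. Under magnification this ball converges to a punctured sphere in the round conformal class, and it contributes at least $-\log2$ in the limit. On the rest of the manifold no regularization takes place, so the contribution is nonnegative. Positivity of the individual loops allows us to discard everything at intermediate scales, and no estimate is needed there.

The ingredients have a long history. The domination of a bundle heat kernel by a scalar one is Kato's inequality \cite{HSU}. It was used to bound determinants in gauge theory in \cite{SS,BFS}. For the description of determinants through Brownian loops see \cite{LW,APPS}. The blow-up by the Green's function is Schoen's \cite{Sc}. The use of $D^2=\nabla^*\nabla$ on the blow-up follows Witten's proof of the positive mass theorem \cite{Wi}; see also \cite{AH}. The positive mass theorem itself is not used. The standard facts on heat kernels that we rely on are stated as (H1)--(H4) in the Appendix.

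\section{Conformal invariance and the value on the round sphere}

Let $P$ be $L$ or $D^2$, and assume that $P>0$. Its heat trace has an expansion $A_0t^{-3/2}+A_1t^{-1/2}+O(t^{1/2})$ as $t\to0$, and it decays exponentially as $t\to\infty$. Splitting the Mellin integral at $t=1$ gives, for $|\operatorname{Re}s|<1/2$,
\[
\Gamma(s)\zeta_P(s)=\int_0^\infty t^{s-1}\big(\Tr e^{-tP}-A_0t^{-3/2}-A_1t^{-1/2}\big)\,dt .
\]
Thus $\zeta_P(0)=0$, and
\begin{equation}\label{mellin}
-\log\det P=\int_0^\infty\big(\Tr e^{-tP}-A_0t^{-3/2}-A_1t^{-1/2}\big)\frac{dt}{t}.
\end{equation}

\begin{lemma}[\cite{PR,BO}]\label{conf}
On metrics of positive Yamabe type, $\det L$ and $\det D^2$ depend only on the conformal class.
\end{lemma}

\begin{proof}
Let $g_u=e^{2u\omega}g$. By conformal covariance, $L_{g_u}$ and $D_{g_u}$ are conjugate to $e^{-2u\omega}L_g$ and $e^{-u\omega}D_g$, by multiplication operators. In both cases $\partial_u\zeta_P(s)=2s\Tr(\omega P^{-s})$. The expansion of $\Tr(\omega e^{-tP})$ has no constant term, and $P$ has no kernel. So $\Tr(\omega P^{-s})$ vanishes at $s=0$, and $\partial_u\zeta_P'(0)=0$.
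\end{proof}

\begin{lemma}\label{round}
For every metric on $S^3$ conformal to the round one, $\Phi=-\log2$.
\end{lemma}

\begin{proof}
By Lemma \ref{conf} we may take the unit sphere. There $L$ has eigenvalues $j^2-\frac14$ with multiplicity $j^2$, for $j\geq1$. The operator $D^2$ has eigenvalues $x^2$ with multiplicity $2(x^2-\frac14)$, for $x\in\{\frac12,\frac32,\dots\}$. Consider
\[
E(s)=\sum_{j\geq1}j^2\Big[(j-\tfrac12)^{-s}-(j+\tfrac12)^{-s}\Big]^2 .
\]
Its $j$th term is $s^2j^{-2s}(1+O(j^{-2}))$, locally uniformly in $s$. Since the Riemann zeta function is regular at $0$, the continuation of $E$ is $O(s^2)$ at $s=0$. Expanding the square gives
\[
E(s)=\sum_x\big(2x^2+\tfrac12\big)x^{-2s}-2\zeta_L(s).
\]
Consequently
\[
2\zeta_L(s)-\zeta_{D^2}(s)=\sum_xx^{-2s}-E(s)=(2^{2s}-1)\zeta(2s)+O(s^2).
\]
The derivative at $s=0$ is $\Phi=2\zeta(0)\log2=-\log2$.
\end{proof}

\section{Brownian loops and a density for the ratio of determinants}

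In this section $(X,h)$ is a Riemannian spin three-manifold with $R\geq0$, not necessarily complete. For an open set $U\subseteq X$, let $k^U_t$ and $K^U_t$ be the Dirichlet heat kernels of $L$ and $D^2$ on $U$. Define
\[
z^U(t,x)=2k_t^U(x,x)-\tr K^U_t(x,x),\qquad x\in U,\quad t>0 .
\]
Let $\mu_{t,x}$ be the Wiener measure on loops of duration $t$ based at $x$. For such a loop $\gamma$ put $\sigma(\gamma)=\frac18\int_0^tR(\gamma_\tau)\,d\tau$, and let $\hol\gamma\in\mathrm{SU}(2)$ be its spinor holonomy. By the Feynman--Kac formula (H1),
\begin{equation}\label{loop}
z^U(t,x)=\int_{\{\gamma\subset U\}}\Big(2e^{-\sigma(\gamma)}-e^{-2\sigma(\gamma)}\tr\hol\gamma\Big)\,d\mu_{t,x}(\gamma).
\end{equation}
The integrand is nonnegative, since $\sigma\geq0$ and $\tr\hol\gamma\leq2$. It is strictly positive when $\sigma>0$.

\begin{lemma}\label{pos}\mbox{}
\begin{itemize}
\item[(1)] If $U\subseteq U'$, then $0\leq z^U\leq z^{U'}$ on $U$.
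\item[(2)] If the sets $U_i$ increase to $U$, then $z^{U_i}$ increases to $z^U$.
\item[(3)] For any point $q$, we have $z^{U\setminus\{q\}}=z^U$ on $U\setminus\{q\}$.
\item[(4)] Put $a=\frac14(4\pi)^{-3/2}R$. As $t\to0$, locally uniformly on $U$,
\[
z^U(t,x)=a(x)t^{-1/2}+O(t^{1/2}).
\]
If $R$ vanishes near $x$, then
\[
z^U(t,x)=\tfrac1{48}(4\pi)^{-3/2}|\Rm(x)|^2\,t^{1/2}+O(t^{3/2}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from \eqref{loop}, because the image of a loop is compact. Part (3) holds because a Brownian loop in dimension three almost surely misses a given point other than its base point.

For (4) we use (H2). The terms of order $t^{-3/2}$ cancel. Those of order $t^{-1/2}$ leave $2(4\pi)^{-3/2}(R/4-R/8)$. Where $R=0$ identically, the two operators are $\Delta$ and $\nabla^*\nabla$. The next coefficients then differ only by the term containing the curvature $\Omega$ of the spinor bundle, and $\tr\Omega_{ij}\Omega_{ij}=-\frac14|\Rm|^2$.
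\end{proof}

We now define the density
\begin{equation}\label{density}
I^U_h(x)=\int_0^\infty\big(z^U(t,x)-a(x)t^{-1/2}\big)\frac{dt}{t}\ \in\ (-\infty,+\infty].
\end{equation}
The integral converges at $t=0$ by Lemma \ref{pos}(4). Its negative part converges at infinity because $z^U\geq0$. The density increases with $U$, and
\begin{equation}\label{sign}
I^U_h(x)\geq0\quad\text{whenever }R(x)=0 .
\end{equation}
The measure $I^U_h\,dv_h$ does not change when $h$ is multiplied by a constant. If $X$ is closed and connected and $R\not\equiv0$, then \eqref{mellin} gives
\begin{equation}\label{total}
\Phi(X,h)=\int_XI^X_h\,dv_h .
\end{equation}

It is in \eqref{density} that the dimension enters. In dimension $n$ the term $|\Rm|^2$ comes with the power $t^{2-n/2}$, which is integrable against $dt/t$ at $0$ only for $n<4$.

\begin{lemma}[Lower semicontinuity]\label{lsc}
Let $U$ be a relatively compact domain with smooth boundary, and let $C\subset U$ be compact. Suppose that $h_j\to h$ in $C^\infty$ on a neighbourhood of $\overline U$, and that all these metrics have $R\geq0$. Then
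\[
\liminf_{j\to\infty}\int_CI^U_{h_j}\,dv_{h_j}\ \geq\ \int_CI^U_h\,dv_h .
\]
\end{lemma}

\begin{proof}
Let $f_j(t,x)=z^U_{h_j}(t,x)-a_{h_j}(x)t^{-1/2}$. By (H3), $f_j$ converges pointwise to the corresponding function for $h$. By the uniformity in (H2), there is a constant $c$ with $|f_j|\leq ct^{1/2}$ for all $j$, all $x\in C$ and $t\leq1$. For $t\geq1$, positivity of $z^U_{h_j}$ gives $f_j\geq-ct^{-1/2}$ after enlarging $c$. The function $\min(t^{1/2},t^{-1/2})$ is integrable against $dt/t$, and the volume densities converge uniformly. So Fatou's lemma applies.
\end{proof}

\section{Concentrating the scalar curvature: Proof of Theorem \ref{B}}

Let $(M,g)$ have positive Yamabe type. The Green's function $G(\cdot,\cdot)$ of $L$ is positive and smooth off the diagonal, and it satisfies
\begin{equation}\label{green}
4\pi\,d(y,y')\,G(y,y')\to1\quad\text{uniformly as }d(y,y')\to0;
\end{equation}
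see \cite{Au}. Fix $p\in M$ and normal coordinates $y$ centred at $p$. Fix also a smooth radial function $\rho\geq0$ on $\R^3$, supported in the open unit ball, with $\int\rho=1$. For small $\eps>0$ set
\[
\rho_\eps(y)=\eps^{-3}\rho(y/\eps),\qquad \varphi_\eps=L^{-1}\rho_\eps>0,\qquad h_\eps=\varphi_\eps^4\,g .
\]
The scalar curvature of $h_\eps$ is $8\varphi_\eps^{-5}\rho_\eps$. It is nonnegative, and it vanishes for $|y|\geq\eps$.

Let $\varphi_0=\rho*(4\pi|x|)^{-1}$ be the Newtonian potential of $\rho$, and let $h_0=\varphi_0^4\,|dx|^2$. Since $\rho$ is radial, $\varphi_0=(4\pi|x|)^{-1}$ for $|x|\geq1$. The inversion $x\mapsto x/|x|^2$ therefore shows that $h_0$ extends to a smooth metric on $S^3=\R^3\cup\{\infty\}$. This metric is conformal to the round one and has $R\geq0$.

The family $h_\eps$ has two limits, which are seen at different scales.

\begin{proposition}\label{limits}
As $\eps\to0$:
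\begin{itemize}
\item[(1)] $h_\eps\to\hat g:=G(\cdot,p)^4g$ in $C^\infty_{\rm loc}(M\setminus\{p\})$;
\item[(2)] in the coordinates $x=y/\eps$, we have $\eps^2h_\eps\to h_0$ in $C^\infty_{\rm loc}(\R^3)$.
\end{itemize}
\end{proposition}

\begin{proof}
The measures $\rho_\eps\,dv_g$ have supports shrinking to $p$ and masses tending to $1$. Since $G$ is smooth off the diagonal, (1) follows.

For (2) put $\psi_\eps(x)=\eps\varphi_\eps(\eps x)$ and $g^\eps=g_{ij}(\eps x)\,dx^idx^j$. Then $\eps^2h_\eps=\psi_\eps^4g^\eps$, and $g^\eps\to|dx|^2$ smoothly on compact sets. Moreover
\[
\psi_\eps(x)=\int\eps\,G(\eps x,\eps x')\,\rho(x')\,dv_{g^\eps}(x') .
\]
By \eqref{green} this converges to $\varphi_0(x)$, locally uniformly. Finally $L_{g^\eps}\psi_\eps=\rho$, so interior elliptic estimates give convergence of all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose $1<r<r'$, and in the coordinates $x=y/\eps$ let
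\[
C_1=\{|x|\leq r\},\qquad U_1=\{|x|<r'\}.
\]
Choose also a relatively compact domain $U_2$ in $N=M\setminus\{p\}$ with smooth boundary, and a compact set $C_2\subset U_2$. For small $\eps$ the subsets $U_1$ and $U_2$ of $M$ are disjoint. The scalar curvature of $h_\eps$ vanishes outside $C_1$.

By Lemma \ref{conf}, $\Phi(M,g)=\Phi(M,h_\eps)$. We apply \eqref{total}, discard the complement of $C_1\cup C_2$ by \eqref{sign}, and then use monotonicity in the domain:
\begin{align*}
\Phi(M,g)&=\int_MI^M_{h_\eps}\,dv_{h_\eps}\ \geq\ \int_{C_1}I^M_{h_\eps}\,dv_{h_\eps}+\int_{C_2}I^M_{h_\eps}\,dv_{h_\eps}\\
&\geq\ \int_{C_1}I^{U_1}_{h_\eps}\,dv_{h_\eps}+\int_{C_2}I^{U_2}_{h_\eps}\,dv_{h_\eps}.
\end{align*}
By scale invariance we may replace $h_\eps$ by $\eps^2h_\eps$ in the first integral of the last line. The ball $U_1$ has only one spin structure. Let $\eps\to0$. Proposition \ref{limits} and Lemma \ref{lsc} give
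\begin{equation}\label{two}
\Phi(M,g)\ \geq\ \int_{|x|\leq r}I^{\{|x|<r'\}}_{h_0}\,dv_{h_0}+\int_{C_2}I^{U_2}_{\hat g}\,dv_{\hat g}.
\end{equation}

Now let $r'\to\infty$. By Lemma \ref{pos}(2),(3) and monotone convergence, the first term tends to the integral of $I^{S^3}_{h_0}$ over $\{|x|\leq r\}$. As $r\to\infty$, this tends to $\Phi(S^3,h_0)$ by \eqref{total}, and $\Phi(S^3,h_0)=-\log2$ by Lemma \ref{round}.

In the second term of \eqref{two}, let first $U_2$ and then $C_2$ increase to $N$. The metric $\hat g$ is scalar-flat, so $a=0$ in \eqref{density}. By monotone convergence the term tends to
\[
\int_N\int_0^\infty z^N(t,x)\,\frac{dt}{t}\,dv_{\hat g}(x).
\]
This proves \eqref{rem}. The integrand is nonnegative by Lemma \ref{pos}(1). If it vanishes identically, then $\Rm_{\hat g}=0$ by Lemma \ref{pos}(4).
\end{proof}

\section{Rigidity and coverings: Completion of the proof of Theorem \ref{A}}

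We first settle the case of equality in the bound $\Phi\geq-\log2$.

\begin{proposition}\label{rigid}
If $(M,g)$ has positive Yamabe type, then $\Phi(M,g)\geq-\log2$. Equality holds if and only if $(M,g)$ is conformally diffeomorphic to the round sphere.
\end{proposition}

\begin{proof}
The inequality is contained in Theorem \ref{B}, and Lemma \ref{round} gives equality for the round conformal class.

Suppose that equality holds. The integrand in \eqref{rem} is continuous and nonnegative, so it vanishes, and $(N,\hat g)$ is flat. By \eqref{green}, in the inverted coordinates $y/|y|^2$ the metric $\hat g$ is asymptotic to a constant multiple of the Euclidean metric. It is therefore complete and has cubic volume growth. A complete flat three-manifold is a quotient of $\R^3$ by a discrete group of isometries acting freely. Cubic volume growth forces this group to be finite, and hence trivial.

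Thus $N$ is isometric to $\R^3$. Its one-point compactification $M$ is simply connected. The Cotton tensor of $g$ vanishes on $N$, and so on $M$ by continuity. A closed simply connected locally conformally flat manifold is conformally diffeomorphic to the round sphere, by Kuiper's theorem \cite{Ku}.
\end{proof}

The dependence on the fundamental group also comes from \eqref{loop}.

\begin{proposition}\label{cover}
Let $(M,g)$ have positive Yamabe type. Let $\widetilde M\to M$ be a connected covering of finite degree $d\geq2$, with the lifted metric and spin structure. Then $\Phi(\widetilde M)<d\,\Phi(M)$.
\end{proposition}

\begin{proof}
By Lemma \ref{conf} we may assume that $R>0$. Let $\tilde x\in\widetilde M$ lie over $x$. Loops at $\tilde x$ correspond to those loops at $x$ whose lift from $\tilde x$ is closed. This correspondence preserves the Wiener measure, the function $\sigma$ and the holonomy.

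The remaining loops at $x$ have total mass $\sum_{\tilde x'}\tilde p_t(\tilde x,\tilde x')>0$. Here $\tilde p_t$ is the heat kernel of $\Delta$ on $\widetilde M$, and the sum runs over the other points above $x$. The integrand in \eqref{loop} is strictly positive. Hence $z^{\widetilde M}(t,\tilde x)<z^M(t,x)$ for all $t>0$.

Since $a(\tilde x)=a(x)$, we obtain $I^{\widetilde M}(\tilde x)<I^M(x)$. Integration over $\widetilde M$ and \eqref{total} give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\pi_1(M)$ is trivial, the theorem is Proposition \ref{rigid}. If it has finite order $d\geq2$, we apply Propositions \ref{cover} and \ref{rigid} to the universal cover. This gives $\Phi(M)>-(\log2)/d$.

Suppose that $\pi_1(M)$ is infinite. By Perelman's classification \cite{Pe}, a closed oriented three-manifold with positive scalar curvature is a connected sum of spherical space forms and copies of $S^1\times S^2$. So $\pi_1(M)$ is a free product of finite groups and infinite cyclic groups, and it is residually finite. Therefore $M$ has connected finite coverings of arbitrarily large degree $d$. For each of them $\Phi(M)>-(\log2)/d$, and we conclude that $\Phi(M)\geq0$.

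The same conclusion holds for any one of these coverings $\widetilde M$, whose fundamental group is again infinite. A further application of Proposition \ref{cover} gives $\Phi(M)>\Phi(\widetilde M)/d\geq0$.

Thus \eqref{main} holds in all cases, and it is strict unless $M$ is simply connected. The statement about equality follows from Proposition \ref{rigid}.
\end{proof}

\section{Optimality of the exponent and of the constant: Proof of Theorem \ref{C}}\label{sharp}

\begin{proof}[Proof of part \textup{(1)}]
Let $X_1,X_2,X_3$ be a left invariant orthonormal frame on the unit sphere $S^3=\mathrm{SU}(2)$, with $[X_1,X_2]=2X_3$ and cyclically. The metric $g_\eps$ makes $X_1,X_2,\eps^{-1}X_3$ orthonormal. Its scalar curvature is $8-2\eps^2$. The eigenvalues of its Laplacian are
\[
m(m+2)-j^2+\eps^{-2}j^2,\qquad m\geq0,\quad j=-m,-m+2,\dots,m,
\]
each counted $m+1$ times.

By Lemma \ref{conf} we may work with the homogeneous metric $\eps^{-2}g_\eps$, of volume $2\pi^2\eps^{-2}$. It lives on a circle bundle with fibres of length $2\pi$ over a round sphere of radius $1/(2\eps)$. The curvature form of the bundle is parallel and has norm $O(\eps)$. Hence these metrics have uniformly bounded geometry, and they converge in the pointed $C^\infty$ sense to the flat manifold $\R^2\times(\R/2\pi\mathbb Z)$.

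We must identify the limiting spin structure. The left invariant frame lifts to the spin structure, because $S^3$ is simply connected. Koszul's formula gives $\nabla_{X_3}X_1=(2-\eps^2)X_2$. Along a fibre the frame thus turns through the angle $2\pi(2-\eps^2)$ relative to a parallel frame. The spinor holonomy of the fibre therefore has eigenvalues $e^{\pm i\pi(2-\eps^2)}$, which tend to $1$. So the limiting spinor bundle is trivial as a flat bundle.

Let $k^\eps_t$ and $K^\eps_t$ be the values on the diagonal of the heat kernels of $L$ and $D^2$ for $\eps^{-2}g_\eps$. By (H3) and (H4), for every $t>0$,
\begin{equation}\label{conv}
\lim_{\eps\to0}k^\eps_t=\lim_{\eps\to0}\tfrac12\tr K_t^\eps=(4\pi t)^{-3/2}\sum_{w\in\mathbb Z}e^{-\pi^2w^2/t}.
\end{equation}

To pass to the limit in \eqref{mellin} we need a bound for large $t$. Put $l=m-|j|$, so that $m(m+2)-j^2\geq l^2$. For $\eps\leq1$ and $t\geq1$,
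\begin{align*}
\Tr e^{-tL}&\leq\sum_{j\in\mathbb Z}\sum_{l\geq0}(l+|j|+1)\,e^{-tj^2-t\eps^2(l^2+3/4)}\\
&\leq c\,e^{-3t\eps^2/4}\Big(1+\frac1{t\eps^2}\Big)\ \leq\ \frac{c'}{t\eps^2}.
\end{align*}
Dividing by the volume and using Lemma \ref{pos}(1), we get $0\leq\frac12\tr K^\eps_t\leq k^\eps_t\leq c''/t$. For $t\leq1$ the integrand of \eqref{mellin}, divided by the volume, is uniformly $O(t^{1/2})$ by (H2). The coefficient $A_1$, divided by the volume, is $O(\eps^2)$.

Dominated convergence and \eqref{conv} now give
\[
\lim_{\eps\to0}\frac{-\log\det L}{2\pi^2\eps^{-2}}
=\int_0^\infty(4\pi t)^{-3/2}\sum_{w\neq0}e^{-\pi^2w^2/t}\,\frac{dt}t=\frac{\zeta(3)}{8\pi^4}.
\]
For $D^2$ the limit is twice this number. These are the stated asymptotics. For $\theta<2$ they imply that $\log\det D^2-\theta\log\det L\to-\infty$.
\end{proof}

\begin{proof}[Proof of part \textup{(2)}]
On the product, each of the two operators has the form $-\partial_\tau^2+B$ with $B$ a positive operator on $S^2$. Let $\nu^2$ run through the eigenvalues of $B$. Poisson summation in \eqref{mellin} gives
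\[
\log\det(-\partial_\tau^2+B)=\beta\,\zeta_B(-\tfrac12)+2\sum_\nu\log\big(1\mp e^{-\beta\nu}\big),
\]
with the upper sign for periodic sections and the lower sign for antiperiodic ones.

For $L$ we have $\nu=j+\frac12$ with multiplicity $2j+1$, for $j\geq0$. Then $\zeta_B(-\frac12)=2(2^{-2}-1)\zeta(-2)=0$. For $D^2$ we have $\nu=j$ with multiplicity $4j$, for $j\geq1$. Then $\zeta_B(-\frac12)=4\zeta(-2)=0$. The remaining sums tend to zero as $\beta\to\infty$, so both determinants tend to $1$.
\end{proof}

\appendix
\section{Facts about heat kernels}

Let $P=\nabla^*\nabla+Q$ act on a Hermitian bundle with unitary connection over a Riemannian three-manifold. Assume that $Q\geq0$ is a smooth scalar function. Let $H^U_t$ be the Dirichlet heat kernel of $P$ on an open set $U$, that is, the heat kernel of the Friedrichs extension. We have used the following standard results.

\medskip\noindent\textbf{(H1) The Feynman--Kac formula} \cite{Hs,Gu}.
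Let $\mu_{t,x}$ be the measure on loops at $x$ of duration $t$ for the diffusion generated by $-\Delta$. Its total mass is the minimal heat kernel of $\Delta$ at $(x,x)$. Then
\[
H^U_t(x,x)=\int_{\{\gamma\subset U\}}\exp\Big(-\int_0^tQ(\gamma_\tau)\,d\tau\Big)(\hol\gamma)^{-1}\,d\mu_{t,x}(\gamma),
\]
where $\hol\gamma$ is stochastic parallel transport around $\gamma$. In $\mathrm{SU}(2)$ an element and its inverse have the same real trace.

\medskip\noindent\textbf{(H2) The local expansion} \cite{Gi,BGV}.
On compact subsets of $U$,
\[
H^U_t(x,x)=(4\pi t)^{-3/2}\Big(1+t\big(\tfrac R6-Q\big)+t^2b_2(x)+O(t^3)\Big).
\]
Where $R$ and $Q$ vanish identically,
\[
b_2=\tfrac1{180}\big(|\Rm|^2-|\mathrm{Ric}|^2\big)+\tfrac1{12}\Omega_{ij}\Omega_{ij},
\]
with $\Omega$ the curvature of the bundle. The remainder is uniform for families of operators that are uniformly elliptic and bounded in $C^\infty$ on a fixed neighbourhood of the compact set. The boundary of $U$ contributes only terms of size $O(e^{-c/t})$.

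\medskip\noindent\textbf{(H3) Continuity in the metric.}
Let $U$ be relatively compact with smooth boundary, and let $h_j\to h$ in $C^\infty$ near $\overline U$. Then $k^U_t(x,x)$ and $\tr K^U_t(x,x)$ converge for all $t>0$ and $x\in U$.

Indeed, the Bourguignon--Gauduchon isometries \cite{BG} and the ratio of the volume densities identify all the operators with operators on one Hilbert space. These have a common domain and smoothly converging coefficients. Their resolvents, and hence their heat semigroups, converge in norm. Interior estimates then give convergence of the kernels.

\medskip\noindent\textbf{(H4) Large loops.}
Consider complete manifolds with uniformly bounded curvature and with injectivity radius uniformly bounded below. For fixed $t$, the $\mu_{t,x}$-mass of the loops that leave the ball of radius $r$ about $x$ tends to zero as $r\to\infty$, uniformly in the manifold. This follows from the Gaussian upper bound for the heat kernel \cite{Hs,Gu}. Together with (H1) and (H3), it shows that heat kernels on the diagonal converge under pointed smooth convergence of such manifolds.

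\end{document}
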